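\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{constr}[theorem]{Construction}
\setlist[enumerate]{label=\upshape(\alph*)}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\let\phi=\varphi

\begin{document}
\title{The space of extremal triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hypergraph Tur\'an problems, stability, hypergraph limits}

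\begin{abstract}
The extremal configurations of a Tur\'an problem form a compact space. We determine exactly which spaces arise for triple systems. Arbitrary forbidden families yield all nonempty compact metrizable spaces. Finite families yield precisely the nonempty effectively closed subsets of the Hilbert cube, and a single forbidden triple system always suffices. We also prove a structure theorem for every Tur\'an problem on triple systems: each extremal limit can be deformed, through extremal limits, into one that involves no randomness. Hence the Tur\'an density is attained by a measurable subset of $[0,1]^3$, and the stability number equals the number of extremal limits. The structure theorem fails for $4$-graphs.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability}
Let $\cF$ be a family of $3$-uniform hypergraphs (also called $3$-graphs or triple systems), each having at least one edge. Its \emph{Tur\'an density} $\pi(\cF)$ is the limit of the largest edge density of an $n$-vertex $3$-graph with no subgraph in $\cF$. Following Mubayi~\cite{Mu}, call $\cF$ \emph{$t$-stable} if there are $n$-vertex $3$-graphs $G_1(n),\dots,G_t(n)$ such that every $\cF$-free $3$-graph of order $n$ and density $\pi(\cF)-o(1)$ is within edit distance $o(n^3)$ of one of them. The least such $t$, or $\infty$ if there is none, is the \emph{stability number} $\xi(\cF)$.

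For graphs the stability number is always $1$ (see~\cite{Si}). For the tetrahedron $K_4^3$, the constructions of Kostochka~\cite{Ko} give a large continuous family of conjectured extremal configurations, and this is widely regarded as a reason why $\pi(K_4^3)$ is unknown. One is led to ask what the set of extremal configurations of a Tur\'an problem can look like.

To make this precise, let $p(G,H)$ be the probability that a random set of $v(G)$ vertices of $H$ induces a copy of $G$. A sequence $(H_n)$ with $v(H_n)\to\infty$ \emph{converges} if $p(G,H_n)$ converges for every $G$. After fixing a computable enumeration of the finite $3$-graphs, its \emph{limit} is a point of the Hilbert cube $[0,1]^{\NN}$. The \emph{extremal space} $\cE(\cF)$ consists of the limits of $\cF$-free sequences whose density tends to $\pi(\cF)$. It is nonempty and compact.

Liu and Mubayi~\cite{LM} found a finite family with two extremal configurations. Liu, Mubayi, and Reiher~\cite{LMR}, whose paper is our starting point, obtained every finite number. Hou, Li, Liu, Mubayi, and Zhang~\cite{HLLMZ} constructed a finite family with a continuum of extremal configurations, and Liu and Pikhurko~\cite{LP} one whose extremal shadow densities form a Cantor set. Recently Li and Liu gave a single $3$-graph with $\xi=\infty$~\cite{LL1}. They also proved that in large uniformity it is undecidable whether the extremal space of a finite family is a point, or whether it is connected~\cite{LL2}.

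Our first main result is a complete classification. A subset of $[0,1]^{\NN}$ is \emph{effectively closed} if its complement is the union of a computable sequence of open boxes, each given by finitely many strict inequalities between coordinates and rational numbers.

\begin{theorem}\label{thm:spaces}
Let $X$ be a nonempty topological space.
\begin{enumerate}
\item There is a family $\cF$ of triple systems with $\cE(\cF)$ homeomorphic to $X$ if and only if $X$ is compact and metrizable.
\item There is a finite such family if and only if $X$ is homeomorphic to an effectively closed subset of $[0,1]^{\NN}$. In this case $\cF$ can be chosen to have a single member.
\end{enumerate}
\end{theorem}

Thus every finite simplicial complex, the Menger sponge, and the Hilbert cube itself are extremal spaces of single triple systems. Finite discrete spaces correspond to the phenomenon discovered in~\cite{LMR}. The proof also gives the following.

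\begin{corollary}\label{cor:noncomp}
There is a triple system $F$ such that no point of $\cE(F)$ is computable.
\end{corollary}

\subsection{Deterministic configurations}
Our second main result says that, despite Theorem~\ref{thm:spaces}, all Tur\'an problems for triple systems share a structural feature. A symmetric measurable set $A\subseteq[0,1]^3$ may be viewed as a $3$-graph on $[0,1]$, and the subgraphs induced by more and more random points converge almost surely. Limits of this form are called \emph{deterministic}. Blow-ups, iterated blow-ups, and Kostochka's constructions have deterministic limits. The cyclic triangles of a random tournament do not.

\begin{theorem}\label{thm:det}
For every family $\cF$ of triple systems, every point of $\cE(\cF)$ is joined by a path in $\cE(\cF)$ to a deterministic limit.
\end{theorem}

\begin{corollary}\label{cor:det}
Let $\cF$ be a family of triple systems.
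\begin{enumerate}
\item There is an $\cF$-free symmetric measurable subset of $[0,1]^3$ of measure $\pi(\cF)$.
\item We have $\xi(\cF)=|\cE(\cF)|$, where infinite cardinalities are read as $\infty$.
\end{enumerate}
\end{corollary}

It is classical that $\pi(\cF)$ is the supremum of the densities of $\cF$-free blow-ups~\cite{BS}. This does not give (a), since a limit of deterministic limits need not be deterministic. In fact (a) is false for $4$-graphs (Proposition~\ref{prop:four}). As far as we know it is new even for the tetrahedron. By (b), uniqueness of the extremal limit always implies stability in edit distance.

Several ingredients of the proofs have precedents. Li and Liu~\cite{LL2} encode finite computations by matchings in the links of distinguished vertices, and they use categorical products to pass to a single forbidden $3$-graph. We use both ideas. Our gadgets, however, impose exact linear equations on the vertex weights along an infinite computation, and we have to identify every extremal limit. Theorem~\ref{thm:det} starts from perturbations in the spirit of Razborov's differential method~\cite{Ra} and ends with a purification argument of Gutmann, Kemperman, Reeds, and Shepp~\cite{GKRS}. The two are connected by the observation that the second variation of the edge density is governed by an integer-valued positive semidefinite kernel.

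\subsection*{Organization}
Section~\ref{sec:limits} collects facts about limits and proves the necessity of the conditions in Theorem~\ref{thm:spaces}. We construct the extremal configurations in Section~\ref{sec:constr} and show in Section~\ref{sec:stab} that there are no others. Section~\ref{sec:single} produces the single forbidden triple system. Section~\ref{sec:det}, which depends only on Section~\ref{sec:limits}, proves Theorem~\ref{thm:det} and Corollary~\ref{cor:det}. Section~\ref{sec:remarks} discusses $4$-graphs and open problems.

\section{Limits}\label{sec:limits}

We use the following standard facts (see~\cite{Au,CR,ES}). Every limit determines a random $3$-graph on $\NN$, its \emph{sample}, whose law is invariant under permutations and whose restrictions to disjoint sets are independent. Conversely, a random $3$-graph with these two properties is the sample of a unique limit, and its restrictions to $[n]$ almost surely converge to this limit. Permutation invariant functions of the sample are almost surely constant. All this remains true for $3$-graphs carrying finitely many further relations.

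Call a limit \emph{$\cF$-free} if its sample is almost surely $\cF$-free. These are exactly the limits of $\cF$-free sequences. So their density is at most $\pi(\cF)$, with equality precisely on $\cE(\cF)$.

A $3$-graph is \emph{$\cF$-hom-free} if no member of $\cF$ has a homomorphism to it. For finite $\cF$, the theorem of Erd\H os~\cite{Er} and the removal lemma (see~\cite{RS}) show that an $\cF$-free $3$-graph of order $n$ can be made $\cF$-hom-free by deleting $o(n^3)$ edges. In particular,
\begin{equation}\label{eq:sup}
\pi(\cF)=\sup\{6|G|/v(G)^3\colon G\text{ is $\cF$-hom-free}\}.
\end{equation}

\begin{lemma}\label{lem:nec}
If $\cF$ is finite, then $\cE(\cF)$ is effectively closed.
\end{lemma}

\begin{proof}
Let $G_1,G_2,\dots$ be our enumeration and put $n_k=2k^3\max_{i\le k}v(G_i)^2$. A point $z$ is an $\cF$-free limit if and only if for every $k$ some $\cF$-free $H$ of order $n_k$ satisfies $|p(G_i,H)-z_i|\le 1/k$ for all $i\le k$. Sufficiency is clear. For necessity apply Chebyshev's inequality to the sample restricted to $[n_k]$, in which the density of $G_i$ has variance at most $v(G_i)^2/n_k$. For each $k$ this condition describes a computable finite union of closed rational boxes. By~\eqref{eq:sup}, extremality adds a computable sequence of rational lower bounds on one coordinate.
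\end{proof}

The graph version of the next lemma is due to Pikhurko~\cite{Pi}.

\begin{lemma}\label{lem:edit}
If $(H_n)$ and $(H_n')$ have the same deterministic limit and $v(H_n)=v(H_n')$, then their edit distance is $o(v(H_n)^3)$.
\end{lemma}

\begin{proof}
Let $A\subseteq[0,1]^3$ represent the limit. Choose independent random points $(y_i,z_i)\in[0,1]^2$, and let $\mathcal B$ be the $\sigma$-algebra on $[0,1]$ generated by the null sets and the functions $x\mapsto\one_A(x,y_i,z_i)$. By the law of large numbers, almost surely $x\mapsto\int_R\one_A(x,y,z)\,dy\,dz$ is $\mathcal B$-measurable for every rational rectangle $R$. So $\one_A$ is unchanged by taking the conditional expectation on $\mathcal B$ in the first coordinate, and by symmetry in each coordinate. Given $\eps>0$, there is therefore a $k$ such that, with positive probability, $A$ is within measure $\eps$ of a union of products of the $2^k$ classes defined by the first $k$ functions.

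Call the list of the sizes of these classes and of the normalized numbers of edges between triples of classes the \emph{profile}. Define random profiles of $H_n$ and $H'_n$ in the same way, using $k$ random pairs of vertices. Their moments are probabilities of events involving boundedly many random vertices. Hence both converge in distribution to the profile of $A$. We can thus choose the pairs so that both profiles tend to the same point, and so that this point describes a partition that is homogeneous up to an error $\eps$. The edit distance is then at most $(2\eps+o(1))v(H_n)^3$.
\end{proof}

\section{Constructions}\label{sec:constr}

Fix a nonempty closed subset $X$ of the Hilbert cube, with coordinates $x_0,x_1,\dots$. We treat two cases together. In the \emph{general case} nothing more is assumed. In the \emph{effective case} $X$ is effectively closed.

\subsection{A system of equations}
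Write the complement of $X$ as the union of a sequence of possibly empty boxes, each given by finitely many conditions $x_j>r$ or $x_j<r$ with dyadic $r\in[0,1)$. Consider a machine with two real registers, initially $r=0$ and $z=1$. At time $i\ge0$ its head is at a position $j=j_i\ge 0$, and it either does nothing or executes one of the instructions
\begin{gather*}
r\leftarrow0,\qquad r\leftarrow r/2,\qquad r\leftarrow(r+1)/2,\\
z\leftarrow\min\{z,(x_j-r)_+\},\qquad z\leftarrow\min\{z,(r-x_j)_+\},\qquad
\text{``require $z=0$, then $z\leftarrow1$''}.
\end{gather*}
The first three instructions can load any dyadic number from $[0,1)$. After the conditions of a box have been processed, $z$ is positive exactly if $x$ lies in that box. Going through all boxes, we obtain a sequence of positions and instructions, independent of $x$, whose requirements are all met if and only if $x\in X$.

In the effective case we let a deterministic Turing machine generate this sequence. It starts on a blank one-sided tape, its head is at $j_i$ at time $i$, and its state determines the instruction, which is ``do nothing'' during its own calculations.

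To each \emph{cell} $(i,j)$ with $i,j\ge0$ we assign a \emph{tile} $T(i,j)$. It contains two \emph{flags}, telling whether $i=0$ and whether $j=0$. It also records whether $j=j_i$ and, if so, the instruction. In the effective case it further records the tape symbol and, if $j=j_i$, the state. Only finitely many tiles occur. Since a Turing machine acts locally, induction on $i$ gives the following.

\begin{fact}\label{f:local}
In the effective case, $T$ is the only array of these tiles whose flags are correct and in which every window of two rows and three columns occurs somewhere in $T$.
\end{fact}

Next we express the run by nonnegative real variables subject to two forms of constraints. An \emph{equation} says that two disjoint nonempty finite sets of variables have the same sum. An \emph{exclusion} says that the product of two distinct variables is zero.

Each cell has variables named $c,x,r,z,r',z'$, where $c$ serves as the local unit. The cell $(0,0)$ imposes $r=0$ and $z=c$. The cell $(i,j_i)$ imposes the requirement of its instruction, if any, and that $(r',z')$ results from $(r,z)$ by this instruction, with $x$ in place of $x_j$ and $c$ in place of $1$. This is done with new auxiliary variables $w$ as follows.
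\[
\begin{array}{ll}
y=0\colon & yc=0,\\
y=a/2\text{ or }y=(a+b)/2\colon & y=w,\text{ and }y+w=a\text{ or }y+w=a+b,\\
y=(a-b)_+\colon & y+b=w+a\text{ and }yw=0,\\
y=\min\{a,b\}\colon & w=(a-b)_+\text{ and }y+w=a.
\end{array}
\]
Each of the six variables $y$ listed above gets two \emph{copies} $y^*,y^{**}$, with equations $y^*=y$ and $y^{**}=y$. We \emph{transmit} a variable $v$ to $y$ by the equation $v=y^*+y^{**}$. Transmit $c,r,z,r',z'$ of the cell $(i,j)$ to the variables of the same names in $(i,j+1)$. Transmit $c,x,r',z'$ of $(i,j)$ to $c,x,r,z$ of $(i+1,j)$. Give $c$ eight further copies in the cell $(0,0)$, and add a \emph{root} variable $\rho$, located at $(0,0)$, with the equation that $\rho$ is their sum. Finally, every variable $y$ introduced so far, other than $\rho$ and those named $c$, gets a partner $\bar y$ in its cell with $y+\bar y=c$. Call the resulting system $\Sigma$.

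\begin{fact}\label{f:solutions}
Fix $a>0$. The nonnegative solutions of $\Sigma$ with $\rho=a$ correspond bijectively to the points $x\in X$, via $x(0,j)=x_j\,c(0,j)$. Every variable depends continuously on $x$, and every variable of the cell $(i,j)$ other than $\rho$ is at most $c(i,j)=2^{-i-j-3}a$.
\end{fact}

\begin{proof}
The root equation and the transmissions determine all $c(i,j)$. After division by $c(i,j)$, the variable $x$ is constant in each column and lies in $[0,1]$, while $r,z,r',z'$ are constant in each row. By induction the latter are the registers before and after step $i$. The other variables of the cells are determined by these and lie in $[0,1]$. Only the requirements remain, and they say $x\in X$.
\end{proof}

The \emph{sort} of a variable consists of its name and the tile of its cell. The equations fall into finitely many \emph{kinds}: one for each internal equation of each tile, including the root equation, and one for each of the nine transmissions. For a kind $e$ let $A_e$ and $B_e$ be the sets of sorts that occur on the left and on the right. We write $\rho$ and the transmitted variables on the left. The sets $A_e$ and $B_e$ are disjoint. Every variable with sort in $A_e\cup B_e$ occurs in exactly one equation of kind $e$. There is a \emph{displacement} $\delta_e\in\{(0,0),(0,1),(1,0)\}$ such that each equation of kind $e$ consists of all variables with sort in $A_e$ of some cell and all variables with sort in $B_e$ of the cell shifted by $\delta_e$. Exclusions occur within cells and depend only on the tile.

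\subsection{The extremal configurations}
Let $g$ be the number of kinds and let $m$ be sufficiently large in terms of $\Sigma$. Asymptotic notation involving $m$ refers to $m\to\infty$ with $\Sigma$ fixed. The elements of $[m]$ are called \emph{types}. We identify the sorts and the kinds with the first few types and call these \emph{active}. Put
\[
R_1=\bigl\{\{s,s',e\}\colon e\text{ is a kind and }s,s'\in A_e\cup B_e\text{ are distinct}\bigr\}.
\]
Obtain $R$ from $R_1$ by adding, for each active type $i$, exactly $i(|R_1|+1)$ triples consisting of $i$ and two inactive types, with no inactive type used twice. The set $R$ does not depend on $m$.

\begin{constr}
The countable $3$-graph $\Gamma$ has the following vertices, each with its evident type:
\begin{itemize}
\item the variables of $\Sigma$;
\item infinitely many \emph{spare} vertices of every sort except that of $\rho$;
\item one vertex of every type that is not a sort.
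\end{itemize}
For each kind $e$ define a graph $\Gamma_e$, whose two \emph{sides} are the vertices with sorts in $A_e$ and in $B_e$. Vertices on opposite sides are adjacent if and only if they occur together in an equation of kind $e$. Distinct vertices on the same side are adjacent if and only if they do not.

Take as edges all triples with three distinct types not forming a member of $R$, and all triples consisting of the vertex of type $e$ and an edge of $\Gamma_e$. Then delete every triple that contains both variables of an exclusion.
\end{constr}

For $a$ in the standard simplex of $\mathbb R^m$ write $a(S)=\sum_{i\in S}a_i$ and set
\[
P(a)=6\sum_{ijk\in\binom{[m]}3\setminus R}a_ia_ja_k+3\sum_ea_e\bigl(a(A_e)^2+a(B_e)^2\bigr).
\]

\begin{lemma}\label{lem:P}
The function $P$ has a unique maximizer $a^*$ on the simplex. We have $a_i^*=1/m+O(m^{-2})$ for all $i$, and $\Lambda=P(a^*)\ge1-3/m+2/m^2-O(m^{-3})$.
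\end{lemma}

\begin{proof}
On the simplex $P=1-3\sum a_i^2+2\sum a_i^3+P_0$, where the cubic form $P_0$ does not depend on $m$. The uniform vector gives the lower bound. Comparing coefficients shows $P\le(\sum a_i)^3-\sum a_i^3$, so every maximizer satisfies $\max a_i\le(4/m)^{1/3}$. On the convex set defined by this inequality, the Hessian of the first expression is $-6I+o(1)$ in operator norm. Its gradient along the simplex at the uniform vector has norm $O(m^{-2})$. The remaining assertions follow from strong concavity.
\end{proof}

For $x\in X$ take the solution from Fact~\ref{f:solutions} with $\rho=a^*_\rho$, and use its values as weights of the variables. The variables of any other sort $s$ have total weight at most $a^*_\rho/2<a^*_s$, and we give the rest of $a_s^*$ to the spare vertices of that sort. The vertex of each remaining type $i$ gets weight $a^*_i$. Draw vertices of $\Gamma$ independently according to these weights, taking a new spare vertex whenever one is needed, and pull back the edges of $\Gamma$. This is the sample of a limit $\phi_x$.

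\begin{lemma}\label{lem:embed}
Every $\phi_x$ has density $\Lambda$, and $x\mapsto\phi_x$ is a homeomorphism of $X$ onto its image.
\end{lemma}

\begin{proof}
The deleted triples have weight zero. The density of $\Gamma_e$ is $a^*(A_e)^2+a^*(B_e)^2$ minus the sum, over the equations of kind $e$, of the squared difference of their two sides. This sum vanishes, so $\phi_x$ has density $\Lambda$. By Fact~\ref{f:solutions} the weights depend continuously on $x$ in the $\ell^1$-norm, so $\phi_x$ is continuous in $x$.

As $X$ is compact, it remains to recover $x$ from the sample. Two vertices have the same type if and only if their codegree has density below $1/2$. This reveals the $m$ classes. For each class count the triples of distinct classes that contain it and are not complete. The result is at most $1$ for an inactive type. For an active type $i$ it is at least $i(|R_1|+1)$ and less than $(i+1)(|R_1|+1)$. So we can name the active classes and read off the graphs $\Gamma_e$. Starting from $\rho$ and following edges between opposite sides, we find the vertices representing $c(0,j)$, and then those representing $x(0,j)$, if any. The ratio of their frequencies gives $x_j$.
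\end{proof}

\section{Stability}\label{sec:stab}

Put $u=100$ in the effective case and $u=\infty$ in the general case. A map $\tau\colon V(H)\to[m]$ is a \emph{valid typing} of a finite $3$-graph $H$ if every subgraph with at most $u$ vertices has a type-preserving homomorphism to $\Gamma$. This section proves the following.

\begin{proposition}\label{prop:stab}
Let $\phi$ be the limit of a sequence $(H_n)$ of $3$-graphs with valid typings. Then $\phi$ has density at most $\Lambda$, with equality only if $\phi=\phi_x$ for some $x\in X$.
\end{proposition}

For each kind $e$ define a graph $G_e$ on the vertices of $H_n$ with types in $A_e\cup B_e$: two of them are adjacent if they form an edge with some vertex of type $e$. Pass to a subsequence along which the $3$-graphs converge together with their types and these graphs. Let $\bH$ be the resulting sample and let $a_i$ be the probability of type $i$. All statements about $\bH$ hold almost surely. Adding one witness in $H_n$ for each graph edge shows the following.

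\begin{itemize}
\item[(V)] Any $k$ vertices of $\bH$, together with any $\ell$ edges of the graphs $G_e$ between them, where $k+\ell\le u$ is finite, can be mapped to $\Gamma$ so that types and triples are preserved and the chosen edges of $G_e$ go to edges of $\Gamma_e$.
\end{itemize}

We also use a consequence of de Finetti's theorem. The further vertices standing in a prescribed relation to finitely many given vertices form a set that has a density, and this set is empty if its density is zero.

\smallskip
\noindent\textbf{Part I. Blocks.} Edges of $G_e$ between its two sides are called \emph{cross edges}.

\begin{claim}\label{clm:blocks}
The density $\gamma_e$ of $G_e$ is at most $a(A_e)^2+a(B_e)^2$. If equality holds, then the cross edges form vertex-disjoint complete bipartite graphs, called \emph{blocks} of kind $e$. The two sides of a block have the same positive density, and two distinct vertices on the same side of $G_e$ are nonadjacent if and only if they lie in a common block.
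\end{claim}

\begin{proof}
Let $d(v)$ be the density of the cross neighbors of $v$, and $\kappa(v)$ the density of its nonneighbors on its own side. Both are $0$ for vertices outside $G_e$. Then
\[
\gamma_e=a(A_e)^2+a(B_e)^2-\EE\,\kappa(1)+\EE\,d(1).
\]
By (V), two vertices with a common cross neighbor are nonadjacent. So $\kappa(v)\ge d(w)$ for every cross edge $vw$. Let $J$ be the event that $12$ is a cross edge. Exchangeability gives
\[
\EE\,\kappa(1)\ge\EE\Bigl[\one_J\frac{\kappa(1)}{d(1)}\Bigr]
\ge\EE\Bigl[\one_J\frac{d(2)}{d(1)}\Bigr]
=\frac12\,\EE\Bigl[\one_J\Bigl(\frac{d(2)}{d(1)}+\frac{d(1)}{d(2)}\Bigr)\Bigr]\ge\EE\,d(1).
\]
In the case of equality, $d(v)=0$ implies $\kappa(v)=0$, and $\kappa(v)=d(w)=d(v)$ for every cross edge $vw$. Thus the cross neighbors of $w$ are exactly $v$ and the nonneighbors of $v$ on its own side. This gives the stated structure.
\end{proof}

By (V) the density of $\phi$ is at most $6\sum_{ijk\notin R}a_ia_ja_k+3\sum_ea_e\gamma_e\le P(a)\le\Lambda$. From now on assume equality. Then $a=a^*$, and equality holds in Claim~\ref{clm:blocks} for every $e$. Moreover, the edges of $\bH$ are exactly the triples with distinct types not forming a member of $R$, and the triples consisting of a vertex of type $e$ and an edge of $G_e$.

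\smallskip
\noindent\textbf{Part II. Clusters.} Let $v,v'$ be distinct vertices of the same sort in a common block. Any map in (V) that preserves their edges to a common cross neighbor sends them to the same variable. So they are nonadjacent in every $G_e$, and they share a block of every kind involving their sort. A block that meets a sort does so in a set of positive density. Therefore the vertices lying in blocks split into \emph{clusters} of positive density with the following properties. Each cluster has one sort and lies in one block of every kind involving that sort. Each block contains at most one cluster of each sort. By (V) the vertices of the sort of $\rho$ are pairwise nonadjacent, so they form one cluster, the \emph{root cluster}.

Call a cluster with name $c$ a \emph{unit}. Every other cluster, apart from the root cluster, lies in a block of the kind $y+\bar y=c$ belonging to its sort. We \emph{assign} it to the unit in this block, which has the same tile. Units are assigned to themselves. Distinct clusters assigned to the same unit have distinct sorts.

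A \emph{walk} uses cross edges only. Its displacement is the sum of the vectors $\pm\delta_e$ of its steps, with the positive sign for steps from left to right. Vertices in one cluster have the same cross neighbors, so we may speak of walks between clusters.

\begin{claim}\label{clm:walk}
Two units joined by a walk of length at most $20$ and displacement zero are equal.
\end{claim}

\begin{proof}
Any map in (V) preserving the walk sends both ends to the variable $c$ of the same cell. So the ends have the same sort, and they are equal or nonadjacent in every $G_e$.
\end{proof}

Leaving the root cluster aside, it follows that all clusters on one side of a block are assigned to the same unit, and that for $\delta_e=0$ both sides have the same unit. Every unit with the tile $T(0,0)$ has clusters for its eight copies, and these lie in the only block of the root equation. So there is exactly one such unit, say $C_0$.

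\smallskip
\noindent\textbf{Part III. The grid.}

\begin{claim}\label{clm:grid}
The units can be listed without repetition as $C(i,j)$, $i,j\ge0$, so that $C(i,j)$ has the tile $T(i,j)$. If the left side of a block of kind $e$ is assigned to $C(i,j)$, then its right side is assigned to $C((i,j)+\delta_e)$.
\end{claim}

\begin{proof}
Let $\delta\in\{(0,1),(1,0)\}$. Every unit $C$ lies in a block that transmits $c$ in direction $\delta$. So some unit $C+\delta$ is reached from $C$ by a walk of length at most $3$ and displacement $\delta$. By Claim~\ref{clm:walk} this unit is unique, and the two maps $C\mapsto C+\delta$ are injective and commute. Put $C(i,j)=C_0+i(1,0)+j(0,1)$. By (V), a step in direction $(1,0)$ switches off the flag $i=0$ and preserves the other flag, and similarly for $(0,1)$. Hence $C(i,j)$ has the correct flags. Together with injectivity this shows that these units are distinct.

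Let $C'$ be any unit whose flag for direction $\delta$ is off. It has clusters named $c^*$ and $c^{**}$, each of the same density as $C'$. Each of them lies in a block transmitting $c$ in direction $\delta$, whose left side must be the unique unit $C$ with $C+\delta=C'$. So they lie in the same block, and $C$ has at least twice the density of $C'$. Such backward steps cannot go on forever, and they can end only at $C_0$. Thus every unit is some $C(i,j)$.

In the general case, (V) applied to a walk from $C_0$ to $C(i,j)$ shows that the latter has the tile $T(i,j)$. In the effective case, the six units of a window are connected by five walks of length at most $3$. By (V) their tiles form a window of $T$, and Fact~\ref{f:local} applies. The last assertion of the claim follows from the definition of $C+\delta$.
\end{proof}

Send the root cluster to $\rho$, and each cluster assigned to $C(i,j)$ to the variable of its sort in the cell $(i,j)$. This map is injective, and it sends each block into an equation of the same kind. Different blocks of kind $e$ go into different equations. Otherwise two vertices on their left sides would be assigned to the same unit. By (V) they would then be nonadjacent in $G_e$, contrary to Claim~\ref{clm:blocks}.

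Give each variable the density of its cluster, or $0$ if it has none. All equations hold, because blocks are balanced. Suppose both variables of an exclusion had clusters. Take a vertex from each. These two are joined through their unit, and they form an edge with a vertex whose type occurs in no member of $R$. Now (V) yields an edge of $\Gamma$ containing an excluded pair, which is impossible. So we have a solution of $\Sigma$ with $\rho=a^*_\rho$. It belongs to some $x\in X$, which is a permutation invariant function of $\bH$ and hence constant.

Label each vertex in a cluster by its variable, each other vertex whose type is a sort as a spare vertex of that sort, and each remaining vertex by its type. The labels form an exchangeable sequence with the frequencies defining $\phi_x$, so they are independent with this distribution. By Part~I they determine the edges of $\bH$ just as in the definition of $\phi_x$. Thus $\phi=\phi_x$, and Proposition~\ref{prop:stab} is proved. \qed

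\begin{proof}[Proof of Theorem~\ref{thm:spaces}\,(a)]
Necessity is clear. Every compact metrizable space embeds in the Hilbert cube, so we may use the general case of our construction. Let $\cF$ consist of the finite $3$-graphs with no homomorphism to $\Gamma$. Every $\phi_x$ is $\cF$-free, and every $\cF$-free $3$-graph has a valid typing. By Lemma~\ref{lem:embed} and Proposition~\ref{prop:stab}, $\cE(\cF)=\{\phi_x\colon x\in X\}$ is homeomorphic to $X$.
\end{proof}

\section{A single forbidden triple system}\label{sec:single}

In this section we are in the effective case, so $u=100$. The \emph{relative degree} of a vertex in an $n$-vertex $3$-graph is its degree divided by $n^2/2$. Put $d_m=1-3/m+2/m^2$.

\begin{proposition}\label{prop:single}
There is a $3$-graph $F$ without a valid typing such that every sufficiently large $F$-hom-free $3$-graph with all relative degrees at least $d_m-m^{-5/2}$ has a valid typing.
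\end{proposition}

\subsection{Products}
A \emph{marked} $3$-graph is a $3$-graph in which some pairs of distinct vertices are marked. It is \emph{good} if it has a valid typing that gives the two vertices of each marked pair different types. Homomorphisms of marked $3$-graphs preserve edges and marked pairs. The \emph{product} $A\times N$ has vertex set $V(A)\times V(N)$. A triple in it is an edge if both projections are edges, and a pair is marked if both projections are marked pairs. A \emph{clique} is a set of pairwise marked vertices. It is \emph{solid} if all its triples are edges.

A marked $3$-graph $N$ is \emph{rich} if all relative degrees are at least $d_m-2m^{-5/2}$ and every unmarked pair has codegree at most $4g\,v(N)/m$. Let $\mu$ be the uniform measure on $V(N)$, and let $U(w)$ be the set of vertices not marked with $w$, including $w$ itself. Put
\[
b=16(g+1),\qquad q=100(4b+8),\qquad t=8(q+1)+b.
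\]

\begin{lemma}\label{lem:rich}
Let $N$ be rich. Then $\mu(U(w))\le4/m$ for every $w$, and the average $\omega$ of these numbers is at most $1/m+b/m^2$. Every vertex lies in a solid clique of size $q+1$ that extends to a clique of size $m-t$.
\end{lemma}

\begin{proof}
Each vertex $w$ fails to form an edge with at most a $3/m$ fraction of the ordered pairs. So $\mu(U(w))(1-4g/m)\le3/m$, which gives the first bound. For three independent random vertices, inclusion and exclusion gives $3\omega(1-4g/m)-3(4/m)^2\le3/m$, and the second bound follows.

A given vertex and $q$ random vertices form a solid clique of size $q+1$ with probability $1-O(1/m)$. The vertices marked with all members of such a clique form a set $Z$ with $\mu(Z)\ge1-4(q+1)/m$. By Tur\'an's theorem, $Z$ contains a clique of size at least $\mu(Z)^2/\omega\ge m-t$.
\end{proof}

Call a clique \emph{large} if it has size $m-t$ and contains a solid clique of size $q$. A marked $3$-graph is \emph{ample} if every vertex lies in a large clique. In particular, rich ones are ample. The next proof uses a distinction between rows and columns familiar from colorings of products of cliques~\cite{DSW,BG}.

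\begin{lemma}\label{lem:product}
If $A$ is ample and $N$ is rich, then $A\times N$ is ample. If moreover $A\times N$ is good, then $A$ or $N$ is good.
\end{lemma}

\begin{proof}
Given $(v,w)$, take a large clique containing $v$ and the cliques provided by Lemma~\ref{lem:rich} for $w$. Some bijection between the two cliques of size $m-t$ sends $v$ to $w$ and the solid part into the solid part. Its graph is a large clique containing $(v,w)$.

Let $\tau$ show that $A\times N$ is good. For a large clique $K$ of $A$, call the sets $K\times\{w\}$ its \emph{columns}.

\smallskip
\emph{First case: every large clique has a column on which $\tau$ is injective.}
Let $v\in V(A)$, let $K\ni v$ be large, and let $K\times\{w\}$ be such a column. For $w'\notin U(w)$ the type $\tau(v,w')$ differs from the $m-t-1$ types $\tau(v',w)$ with $v'\in K\setminus\{v\}$. So $\tau(v,\cdot)$ takes some value $\sigma(v)$ on a set of measure at least $1/(2t+2)$.

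Given $S\subseteq V(A)$ with $|S|\le100$, choose independent random vertices $w_v$ of $N$ for $v\in S$. They are distinct and form a solid clique with probability $1-O(1/m)$. They satisfy $\tau(v,w_v)=\sigma(v)$ for all $v\in S$ with probability at least $(2t+2)^{-100}$. So both can happen at once. Then $v\mapsto(v,w_v)$ is a homomorphism from $A[S]$ to $A\times N$ that turns $\tau$ into $\sigma$. Hence $\sigma$ shows that $A$ is good.

\smallskip
\emph{Second case: some large clique $K$ has a repeated type in every column.}
Choose a repeated type for each $w$, and let $Y_i$ be the set of those $w$ for which $i$ is chosen. If $i$ is repeated in the column of $w'$, then it is absent from the column of every vertex marked with $w'$. So $Y_i\subseteq U(w)$ whenever $i$ occurs in the column of $w$. In particular,
\[
\sum_{i=1}^m\Bigl(\mu(Y_i)-\frac1m\Bigr)^2\le\omega-\frac1m\le\frac b{m^2}.
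\]
Thus at most $4b$ of the sets $Y_i$ have measure below $1/(2m)$. At most $8$ of the others fit into $U(w)$, so each column contains at most $4b+8$ types.

Let $K_0\subseteq K$ be solid of size $q$. For each $w$, some type $\sigma(w)$ occurs at least $100$ times on $K_0\times\{w\}$. Given $S\subseteq V(N)$ with $|S|\le100$, choose distinct $v_w\in K_0$ with $\tau(v_w,w)=\sigma(w)$ for $w\in S$. Then $w\mapsto(v_w,w)$ is a homomorphism from $N[S]$ to $A\times N$. Hence $\sigma$ shows that $N$ is good.
\end{proof}

\subsection{From local to global typings}
The partition given by a typing can be read off from the marks.

\begin{lemma}\label{lem:canon}
Let $N$ be rich and let $\tau$ show that $N$ is good. Then $\mu(U(v)\cap U(w))$ is $(1+o(1))/m$ if $\tau(v)=\tau(w)$, and $o(1/m)$ otherwise.
\end{lemma}

\begin{proof}
Each class $V_i=\tau^{-1}(i)$ is contained in $U(v)$ for all $v\in V_i$, so its measure $a_i$ is at most $4/m$. Edges with a repeated type use active types only. Therefore
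\[
d_m-2m^{-5/2}\le1-3\sum a_i^2+2\sum a_i^3+O(m^{-3}).
\]
By strong concavity $\sum(a_i-1/m)^2=O(m^{-5/2})$, and so $a_i=(1+o(1))/m$ for all $i$.

Fix $v$. The ordered pairs $(y,z)$ for which $v,y,z$ do not have distinct types have measure $(3+o(1))/m$. Those among them that form an edge with $v$ have measure $O(m^{-2})$. By the degree condition, the other pairs not forming an edge with $v$ have measure $o(1/m)$. Since unmarked pairs have small codegree, this implies $\mu(U(v)\setminus V_{\tau(v)})=o(1/m)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
Call a pair in a $3$-graph \emph{strong} if its neighborhood contains $g+1$ vertices any two of which lie in a common edge. A valid typing gives the vertices of a strong pair different types. Otherwise each of the $g+1$ vertices would have a kind as its type, and two of them would have the same kind, whereas such vertices never share an edge.

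Let $M$ be sufficiently large in terms of $m$. Let $A$ be the product of all rich marked $3$-graphs on $[M]$ that are not good. There is at least one, namely the complete one with all pairs marked. By Lemma~\ref{lem:product} and induction, $A$ is not good. Obtain $F$ from the $3$-graph underlying $A$ as follows. For each marked pair add $g+1$ new vertices forming edges with it, and for any two of these add a new vertex forming an edge with them. The marked pairs of $A$ are strong in $F$, so $F$ has no valid typing.

Let $H$ be a large $F$-hom-free $3$-graph satisfying the degree condition, and mark its strong pairs. A homomorphism from $A$ to $H$ would extend to $F$. As $A$ maps to each of its factors, every rich $M$-vertex subgraph of $H$, with the inherited marks, is good.

For each vertex $v$, the set of those $w$ for which no triple $vwy$ is an edge has measure at most $3/m$. In the neighborhood of an unmarked pair take a maximal set of vertices that pairwise share edges. It has at most $g$ elements, so the neighborhood has measure at most $3g/m$.

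Let $S\subseteq V(H)$ have size at most $100\,m!$, and extend it at random to a set of size $M$. By the bounded differences inequality and a union bound, some outcome induces a rich $N$ in which the numbers $\mu(U(v)\cap U(w))$, for $v,w\in S$, differ from their values in $H$ by at most $1/(10m)$. This requirement fixes $M$, independently of $H$ and $S$. Write $v\approx w$ if $\mu(U(v)\cap U(w))\ge1/(2m)$ in $H$. Since $N$ is good, Lemma~\ref{lem:canon} shows that $H[S]$ has a valid typing in which $v$ and $w$ have the same type exactly if $v\approx w$.

Consequently $\approx$ is an equivalence relation with at most $m$ classes. There are at most $m!$ ways to give the classes distinct types. If none were valid, each would fail on a set of at most $100$ vertices, and the union $S$ of these sets would contradict the preceding paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spaces}\,(b)]
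Necessity is Lemma~\ref{lem:nec}. For the converse take $F$ from Proposition~\ref{prop:single}. It has no homomorphism to $\Gamma$. So every $\phi_x$ is $F$-free, and $\pi(F)\ge\Lambda>d_m-m^{-5/2}$.

Let a sequence of $F$-free $3$-graphs of orders $n\to\infty$ converge to $\phi\in\cE(F)$. Delete $o(n^3)$ edges to make them $F$-hom-free. Then repeatedly delete a vertex of relative degree less than $d_m-m^{-5/2}$. Only $o(n)$ vertices are deleted, as otherwise we would reach large $F$-free $3$-graphs whose density exceeds $\pi(F)$ by a constant. The remaining $3$-graphs still converge to $\phi$, and they have valid typings. Proposition~\ref{prop:stab} gives $\pi(F)=\Lambda$ and $\phi=\phi_x$ for some $x\in X$. By Lemma~\ref{lem:embed}, $\cE(F)$ is homeomorphic to $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:noncomp}]
There is a nonempty effectively closed set $X\subseteq\{0,1\}^{\NN}$ with no computable point (see~\cite{JS}). The corresponding $\Gamma$ is computable, $a^*$ is algebraic, and the weights decay geometrically. So $\phi_y$ can be computed from $y\in X$. If some $\phi_x$ were computable, then $\{x\}=\{y\in X\colon\phi_y=\phi_x\}$ would be effectively closed. By compactness we could then compute $x$, by waiting until all but one of the strings of a given length have been excluded.
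\end{proof}

\section{Deterministic limits and $\xi(\cF)$}\label{sec:det}

\subsection{Two lemmas}
The first lemma will reduce the randomness on a pair of vertices to a countable choice.

\begin{lemma}\label{lem:integer}
Let $D$ be a bounded symmetric positive semidefinite kernel on $\Omega=[0,1]^3$ that takes integer values almost everywhere. Then $\Omega$ has a countable measurable partition such that $D$ is almost everywhere constant on each product of two parts.
\end{lemma}

\begin{proof}
Let $\lambda_i>0$ be the nonzero eigenvalues of $D$, with orthonormal eigenfunctions $\psi_i$. The compression of $D$ to the step functions of a dyadic partition has trace at most $\|D\|_\infty$. Refining the partition gives $\sum\lambda_i\le\|D\|_\infty$. So $v(\alpha)=(\sqrt{\lambda_i}\psi_i(\alpha))_i$ lies in $\ell^2$ almost everywhere, and $D(\alpha,\beta)=\langle v(\alpha),v(\beta)\rangle$ almost everywhere. By continuity, any two points in the support of the distribution of $v$, equal or not, have an integer inner product. Distinct points of the support are therefore at distance at least $1$. As $\ell^2$ is separable, the support is countable.
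\end{proof}

The second lemma is a version for countably many colors of a theorem in~\cite{GKRS}. The \emph{marginals} of a function on $[0,1]^2$ are its two partial integrals.

\begin{lemma}\label{lem:purify}
Let $(p_c)$ be countably many nonnegative measurable functions whose sum is the indicator of a set $T\subseteq[0,1]^2$. Then, up to a null set, $T$ has a measurable partition into sets $T_c\subseteq\{p_c>0\}$ such that $\one_{T_c}$ has the same marginals as $p_c$.
\end{lemma}

\begin{proof}
Consider all families $(q_c)$ with $q_c\ge0$ and $\sum q_c\le1$ such that $q_c$ vanishes where $p_c$ does and has the same marginals. They form a nonempty convex set, which is compact in the product of the weak$^*$ topologies. Integration shows that they satisfy $\sum q_c=\one_T$. Take an extreme point.

If it is not $\{0,1\}$-valued, then there are $c\ne c'$ and $\eps>0$ such that $q_c,q_{c'}\ge\eps$ on a set $S$ of positive measure. Take a square, of side $2\delta$ say, in which $S$ has density above $3/4$. The points of its lower left quarter whose four translates by $\{0,\delta\}^2$ lie in $S$ form a set of positive measure. Let $h$ be $\pm\eps$ on the four translates of this set, in a chessboard pattern, and $0$ elsewhere. Its marginals vanish. So $(q_c,q_{c'})$ can be replaced by $(q_c\pm h,q_{c'}\mp h)$, contrary to extremality.
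\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}
Let $\phi\in\cE(\cF)$. By the Aldous--Hoover theorem (see~\cite{Au,ES}) there is a Borel function $W\colon[0,1]^6\to[0,1]$ that generates its sample as follows. Choose independent uniform numbers $x_i$ for the vertices and $s_{ij}$ for the pairs. Then make each $ijk$ an edge independently with probability $W(x_i,x_j,x_k;s_{ij},s_{ik},s_{jk})$. This expression is invariant under permutations of $i,j,k$. The indicator of $\{W>0\}$ also generates an $\cF$-free limit. So by extremality we may assume that $W$ is $\{0,1\}$-valued.

For fixed $x,y,z$ take the Hoeffding decomposition of $W$ in its three pair variables. That is, write $W$ as a sum of eight functions, one for each subset of these variables, where each function depends only on the variables in its subset and has mean zero in each of them. Let $W_0(x,y,z)$, $W_1(x,y,z;s)$, $W_2(x,y,z;s,s')$, and $W_3$ be the terms belonging to the first zero, one, two, and three pair variables. The other terms arise from these by symmetry, and $\int W_0=\pi(\cF)$.

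\begin{claim}\label{clm:var}
The following hold.
\begin{enumerate}
\item $\int W_1(x,y,z;s)\,dz=0$ for almost all $(x,y,s)$.
\item $W_3=0$ almost everywhere.
\item For almost all $x$ the kernel $K_x((y,s),(z,s'))=-W_2(x,y,z;s,s')$ is positive semidefinite.
\end{enumerate}
\end{claim}

\begin{proof}
Give the vertices independent random colors from a finite set. Let $h_{ij}$ be a bounded function of $x_i,x_j$, the two colors, and $s_{ij}$, which is symmetric in the two vertices and has mean zero in $s_{ij}$. For small $|\eps|$ draw each $s_{ij}$ with density $1+\eps h_{ij}$. By absolute continuity this generates an $\cF$-free limit. Its density is
\[
\pi(\cF)+3\eps\,\EE[W_1h_{12}]+3\eps^2\,\EE[W_2h_{12}h_{13}]+\eps^3\,\EE[W_3h_{12}h_{13}h_{23}].
\]
So the linear coefficient vanishes and the quadratic one is at most $0$. Now give the vertices further independent random signs, and multiply $h_{ij}$ by the signs of $i$ and $j$. This removes the quadratic term and preserves the cubic one. Hence the cubic coefficient vanishes as well.

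For (a) take $h=\int W_1\,dz$. For (b) use three equally likely colors, with $h=0$ on pairs of equal color and three unrelated functions on the three pairs of different colors. It follows that $W_3$ is orthogonal to all products of bounded functions of its six individual variables in which the last three factors have mean zero. Thus $W_3=0$.

For (c) call a vertex rare with probability $\eta$. Use an arbitrary bounded $h(x,y,s)$ of mean zero in $s$ when $x$ is rare and $y$ is not, and use $0$ on pairs of equal color. The quadratic coefficient is
\[
3\eta\int W_2(x,y,z;s,s')h(x,y,s)h(x,z,s')+O(\eta^2).
\]
So the integral is at most $0$. This remains true without the condition on the mean, because $W_2$ has mean zero in $s$ and in $s'$. Finally, take for $h$ the product of the indicator of an arbitrary measurable set of values $x$ and a member of a countable set of bounded functions of $(y,s)$ that is dense in $L^2$.
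\end{proof}

For $\alpha=(y,s,r)$ and $\beta=(z,s',r')$ in $\Omega$ put
\[
D_x(\alpha,\beta)=K_x((y,s),(z,s'))-K_x((y,r),(z,s'))-K_x((y,s),(z,r'))+K_x((y,r),(z,r')).
\]
By (c) this kernel is positive semidefinite for almost all $x$. Applied to $W$, the same alternating sum in the first two pair variables removes all terms except $W_2$ and $W_3$. Since $W$ is integer-valued and $W_3=0$, the kernel $D_x$ is integer-valued almost everywhere. So Lemma~\ref{lem:integer} applies for almost all $x$.

The partitions can be chosen measurably in $x$. Fix a typical sequence $\alpha_1,\alpha_2,\dots$ of independent random points of $\Omega$, and let $\ell(x,\alpha)$ be the least $n$ such that $D_x(\alpha,\cdot)=D_x(\alpha_n,\cdot)$ almost everywhere. Such an $n$ exists for almost all $(x,\alpha)$; elsewhere put $\ell=1$. Averaging $D_x$ over products of classes gives a bounded Borel function $M$ with
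\begin{equation}\label{eq:step}
D_x(\alpha,\beta)=M\bigl(x,\ell(x,\alpha),\ell(x,\beta)\bigr)\qquad\text{for almost all }(x,\alpha,\beta).
\end{equation}

We want to replace $s_{ij}$ by a function of $x_i$ and $x_j$, and this requires care with null sets. Define a random symmetric function on pairs of distinct points of $[0,1]$ as follows. Attach an independent fair bit to each dyadic square. For $x<y$, let the $n$-th binary digit of the value at $(x,y)$ be the bit of the square of side $2^{-n}$ containing $(x,y)$. Each value is uniform. The values at finitely many distinct pairs have an absolutely continuous joint distribution, because their digits are independent from some place on. Let $f_0,f_1,\dots$ be independent copies of this function.

Consider the following statements, each of which holds almost everywhere: Claim~\ref{clm:var}\,(a) and~(b), equation~\eqref{eq:step}, and for each $F\in\cF$ the vanishing of the product of $W$ over the edges of $F$. In~\eqref{eq:step} the variables $s,r$ belong to the pair $xy$, and $s',r'$ belong to $xz$. Replace any of the pair variables by values of functions $f_k$ on their pairs, never using the same $k$ twice on one pair. By Fubini's theorem, almost surely the statement still holds for almost all values of the remaining variables. There are countably many statements and substitutions. Fix $f_0,f_1,\dots$ for which all of them hold.

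Put $\lambda(x,y,s)=\ell(x,(y,s,f_0(x,y)))$. For $x<y$ define the \emph{label} of $s$ to be the pair $(\lambda(x,y,s),\lambda(y,x,s))$, and let $p_c(x,y)$ be the measure of the set of $s$ with label $c$. We may also assume that, for almost all $x<y$, every label $c$ with $p_c(x,y)>0$ is the label of $f_k(x,y)$ for some $k\ge1$.

Apply Lemma~\ref{lem:purify} to these functions on $T=\{x<y\}$. For $(x,y)\in T_c$ let $f(x,y)=f(y,x)$ be the first $f_k(x,y)$ with $k\ge1$ that has label $c$. The statements above remain true when pair variables are replaced by $f$, since there are only countably many choices for the indices $k$. Adding the two marginals gives, for almost all $x$ and every $n$,
\begin{equation}\label{eq:balance}
\bigl|\{y\colon\lambda(x,y,f(x,y))=n\}\bigr|=\bigl|\{(y,s)\colon\lambda(x,y,s)=n\}\bigr|,
\end{equation}
where $|\cdot|$ denotes Lebesgue measure.

For $\theta\in[0,1]$ modify the sampling procedure by replacing each $s_{ij}$ with $f(x_i,x_j)$, independently with probability $\theta$. This defines an $\cF$-free limit $\phi_\theta$, whose coordinates are polynomials in $\theta$. We have $\phi_0=\phi$, and $\phi_1$ is deterministic. It remains to show that every $\phi_\theta$ has density $\pi(\cF)$.

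The term $W_0$ contributes $\pi(\cF)$. By Claim~\ref{clm:var}\,(a) and (b), the terms with one or three pair variables contribute nothing. Let $\sigma_x$ be the distribution of $(y,f(x,y))$ for uniform $y$, minus Lebesgue measure on $[0,1]^2$. As $W_2$ has mean zero in each pair variable, the three remaining terms contribute
\[
-3\theta^2\int\Bigl(\iint K_x\,d\sigma_x\,d\sigma_x\Bigr)dx.
\]
The projection of $\sigma_x$ to the coordinate $y$ is zero. Therefore, for almost all $x$,
\begin{align*}
\iint K_x\,d\sigma_x\,d\sigma_x
&=\iint D_x\bigl((y,s,f_0(x,y)),(z,s',f_0(x,z))\bigr)\,d\sigma_x(y,s)\,d\sigma_x(z,s')\\
&=\sum_{n,n'}M(x,n,n')\,\sigma_x\{\lambda(x,\cdot,\cdot)=n\}\,\sigma_x\{\lambda(x,\cdot,\cdot)=n'\}=0
\end{align*}
by~\eqref{eq:step} and~\eqref{eq:balance}. This proves Theorem~\ref{thm:det}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:det}]
For (a), let $A$ represent a deterministic point of $\cE(\cF)$. Its points of density one, with respect to centered cubes, form a symmetric set $A'$ of the same measure. If $A'$ contained a copy of some $F\in\cF$, then random points close to the vertices of this copy would span $F$ in $A$ with positive probability. So $A'$ is $\cF$-free.

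For (b), note that samples realize each extremal limit by an $\cF$-free sequence with one member of every order. Suppose that $\cF$ is $t$-stable. Among any $t+1$ such sequences, two are at edit distance $o(n^3)$ along a subsequence, and so they have the same limit. Thus $|\cE(\cF)|\le t$.

Conversely, suppose that $\cE(\cF)$ has exactly $t<\infty$ points. By Theorem~\ref{thm:det} all of them are deterministic. Choose sequences $G_1(n),\dots,G_t(n)$ converging to them. Every $\cF$-free sequence with orders tending to infinity and density tending to $\pi(\cF)$ has a subsequence converging to one of these points. By Lemma~\ref{lem:edit} this subsequence is within $o(n^3)$ of the corresponding $G_i(n)$. Hence $\cF$ is $t$-stable.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:det} fails already in the next uniformity. Let $F$ be the $4$-graph with five vertices and three edges. It is known that $\pi(F)=1/4$ (see Gunderson and Semeraro~\cite{GS}).

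\begin{proposition}\label{prop:four}
Every $F$-free symmetric measurable set $A\subseteq[0,1]^4$ has measure less than $1/4$.
\end{proposition}

\begin{proof}
Suppose that $|A|\ge1/4$, and write $A_x$ and $A_{xyz}$ for the sections of $A$. The four sections belonging to the triples inside an edge are disjoint up to null sets. Integrating over the edges gives $4\int|A_{xyz}|^2\le|A|$. By the Cauchy--Schwarz inequality, $|A_{xyz}|=1/4$ almost everywhere.

So for almost all $x,x'$, the pairs $(y,z)$ with $xx'yz\in A$ have measure $1/4$, and almost all of them satisfy $|A_{xyz}\triangle A_{x'yz}|=1/2$. Thus $|A_x\triangle A_{x'}|\ge1/8$ for almost all $x,x'$. This is impossible, because $L^1([0,1]^2)$ is covered by countably many balls of radius $1/20$.
\end{proof}

The necessity of the conditions in Theorem~\ref{thm:spaces} holds in every uniformity, with the same proof. We have proved their sufficiency only for triple systems, and we expect it in general. For Corollary~\ref{cor:det}\,(b), Proposition~\ref{prop:four} suggests the opposite.

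\begin{problem}
Is there a finite family of $4$-graphs with a unique extremal limit and infinite stability number?
\end{problem}

The triple systems in Theorem~\ref{thm:spaces} have Tur\'an density close to $1$. On the other hand, the example of~\cite{LL1} has infinitely many extremal limits at the smallest positive Tur\'an density.

\begin{problem}
Which spaces arise as $\cE(\cF)$ for families of triple systems with $\pi(\cF)=2/9$?
\end{problem}

\end{document}
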